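\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\e}{\epsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\sep}{sep}

\title{Tight Bounds for the Strong Regularity Lemma\\ with a General Error Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The strong regularity lemma gives every graph a partition $\A$ and an $f(|\A|)$-regular refinement that is $\e$-close to it. Kalyanasundaram and Shapira, and independently Conlon and Fox, showed that for functions such as $f(x)=1/x$ the number of parts must be of Wowzer type. We determine how this number depends on $f$. If regularity is measured in the cut norm then, for every non-increasing $f$ outside a degenerate range, it is a tower whose height is obtained by iterating $h\mapsto h+\e^4/f(T(h))^2$ a total of $\Theta(\e^{-4})$ times, where $T$ is the Tower function. In particular, for $f(x)=(\log^*x)^{-a}$ the height jumps from $\Theta(\log^*(1/\e))$ to $2^{2^{\Theta(\e^{-4})}}$ as $a$ passes $1/2$. The lower bound also holds for Szemer\'edi's original notion of regularity, and is tight for it beyond this threshold. For $f(x)=1/x$ we find the Wowzer height up to a factor $2+o(1)$, and for two variants of the lemma, including that of Conlon and Fox, up to a factor $1+o(1)$.
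\end{abstract}

\section{Introduction}\label{sec:intro}

Szemer\'edi's regularity lemma \cite{Sz} describes an arbitrary graph by a bounded number of quasi-random bipartite graphs. It is a basic tool in extremal combinatorics and property testing, and the bounds in its applications are governed by the number of parts it needs. We study this number for the strong form of the lemma.

We begin with the definitions. For vertex sets $X,Y$ of a graph $G=(V,E)$, let $e(X,Y)$ count the adjacent pairs in $X\times Y$, and let $d(X,Y)=e(X,Y)/|X||Y|$. The pair $(X,Y)$ is \emph{$\gamma$-regular} if $|d(X',Y')-d(X,Y)|\le\gamma$ whenever $X'\subseteq X$, $Y'\subseteq Y$, $|X'|\ge\gamma|X|$ and $|Y'|\ge\gamma|Y|$. The parts of a partition $\Q$ are its \emph{clusters}, and their number $|\Q|$ is its \emph{order}. An \emph{equipartition} has clusters of equal size.\footnote{As usual, in upper bounds we assume that $|V|$ is divisible by the orders of the partitions constructed.} It is \emph{$\gamma$-regular} if all but $\gamma|\Q|^2$ of the $|\Q|^2$ ordered pairs of clusters are $\gamma$-regular. A second standard measure of regularity, due to Lov\'asz and Szegedy \cite{LS}, is
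\[
\irr(\Q)=\frac1{|V|^2}\sum_{X,Y\in\Q}\ \max_{X'\subseteq X,\,Y'\subseteq Y}\Big|e(X',Y')-d(X,Y)|X'||Y'|\Big| .
\]
For an equipartition the definitions give\footnote{If only unordered pairs of distinct clusters are counted, $2\gamma$ becomes $3\gamma+1/|\Q|$. Our lower bounds use only $\irr(\B)\le4f(|\A|)$, so they also hold under that convention whenever $f(x)\ge1/x$.}
\begin{equation}\label{eq:compare}
\irr(\Q)\le\gamma^4\ \Longrightarrow\ \Q\text{ is $\gamma$-regular}\ \Longrightarrow\ \irr(\Q)\le2\gamma .
\end{equation}

Define the Tower and Wowzer functions by $T(0)=W(0)=1$, $T(h+1)=2^{T(h)}$ and $W(h+1)=T(W(h))$. Let $\log^*x$ be the least $h$ with $T(h)\ge x$. Real arguments of functions defined on the integers are rounded down. The regularity lemma provides a $\gamma$-regular partition of order $T(O(\gamma^{-5}))$, and Gowers \cite{Gowers} proved that a tower of polynomial height is necessary. Fox and Lov\'asz \cite{FL} showed that the height needed for $\irr(\Q)\le\gamma$ is $\Theta(\gamma^{-2})$.

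Alon, Fischer, Krivelevich and Szegedy \cite{afks} found a way to let the error depend on the order of the partition.

\begin{definition}\label{def:reg}
Let $\A$ be an equipartition of order $k$, and let $\B$ cut each of its clusters into $\ell$ equal parts. A pair $(A,A')$ of clusters of $\A$ is \emph{good} if all but at most $\e\ell^2$ of the pairs of clusters $U\subseteq A$, $U'\subseteq A'$ of $\B$ satisfy $|d(U,U')-d(A,A')|<\e$. We say that $\B$ is \emph{$\e$-close} to $\A$ if at least $(1-\e)\binom k2$ of the unordered pairs of distinct clusters are good.

Suppose that this holds and that $k\ge1/\e$. Then $(\A,\B)$ is an \emph{$(\e,f)$-regular} partition if $\B$ is $f(k)$-regular, and an \emph{$(\e,f)$-uniform} partition if $\irr(\B)\le f(k)$.
\end{definition}

\begin{theorem}[Alon et al.\ \cite{afks}]
For every $\e>0$ and $f:\mathbb N\to(0,1)$ there is a least integer $S(\e,f)$ such that every graph has an $(\e,f)$-regular partition with $|\B|\le S(\e,f)$.
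\end{theorem}

Let $S_\square(\e,f)$ be the corresponding number for uniform partitions. For $f(x)=1/x$ the proof in \cite{afks} gives $S(\e,f)\le W(O(\e^{-4}))$. Kalyanasundaram and Shapira \cite{KS} constructed a graph which forces $|\A|\ge W(\sqrt{\log(1/\e)}/100)$.

Conlon and Fox \cite{CF} independently proved a stronger bound. They replaced closeness by the condition $q(\B)\le q(\A)+\e$, where $q(\Q)=|V|^{-2}\sum_{X,Y\in\Q}|X||Y|d(X,Y)^2$. Assuming $f\le2^{-100}\e^6$, they showed that the order must be at least the result of about $2^{-20}/\e$ iterations of $k\mapsto T(2^{-70}\e^5/f(k))$. For $f(x)=\e/x$ they deduced the bound $W(\Omega(\e^{-1/7}))$.

Our main result gives matching bounds as a function of both $\e$ and $f$. Put
\begin{equation}\label{eq:H}
\bar f(h)=f\big(\max\{T(h),\lceil1/\e\rceil\}\big),\qquad H(0)=0,\qquad H(i+1)=H(i)+\frac{\e^4}{\bar f(H(i))^2}.
\end{equation}

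\begin{theorem}\label{thm:main}
There are absolute constants $c,\e_0>0$ such that the following hold for every $\e<\e_0$ and every non-increasing $f:\mathbb N\to(0,1)$.
\begin{enumerate}
\item[(a)] There is a graph in which every $(\e,f)$-regular partition and every $(\e,f)$-uniform partition has $|\A|\ge T(H(c\e^{-4}))$.
\item[(b)] If $\bar f(0)^2\log^*(1/\e)\le1$, then $S_\square(\e,f)\le T(H(26\e^{-4}))$.
\item[(c)] If $f(x)\le(\log^*x)^{-a}$ for all $x\ge1/\e$, where $a>1/2$ and $\e$ is small in terms of $a$, then $S(\e,f)\le T(H(C_a\e^{-4}))$ for a constant $C_a$.
\end{enumerate}
\end{theorem}

The hypothesis of (b) holds whenever $f\le\e$, which is the normalization used in \cite{afks,CF}. It fails only when the prescribed minimum order $1/\e$ already exceeds a tower of height $\bar f(0)^{-2}$. Here are some cases of the theorem.

\begin{corollary}\label{cor:examples}
As $\e\to0$, the tower height $\log^*S_\square(\e,f)$ is
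\[
\begin{array}{ll}
\Theta(\e^{-2})&\text{for } f(x)=\e,\\[2pt]
\Theta(\log^*(1/\e))&\text{for } f(x)=(\log^*x)^{-a}\text{ with fixed }0<a\le1/2,\\[2pt]
2^{2^{\Theta(\e^{-4})}}&\text{for } f(x)=(\log^*x)^{-a}\text{ with fixed }a>1/2,\\[2pt]
T(\Theta(\e^{-4}))&\text{for } f(x)=2^{-\log^*x}.
\end{array}
\]
The last two estimates also hold for $\log^*S(\e,f)$.
\end{corollary}

A remark in \cite{KS} suggests that $T(\e^{-5})$ parts suffice when $f(x)=1/\log^*x$, and that every faster decay forces a Wowzer-type bound. The last two lines show that both suggestions need to be amended.

In the Wowzer range our construction is efficient enough to give leading constants. Call $(A,A')$ \emph{concentrated} if it satisfies the definition of a good pair with $d(A,A')$ replaced by some number in $[0,1]$. Define \emph{weakly $\e$-close} as in Definition \ref{def:reg}, with concentrated pairs in place of good ones.

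\begin{theorem}\label{thm:const}
Fix a non-increasing $f$ with $\log^*(1/f(x))=\log^*x+O(1)$, for example $1/x$, $2^{-x}$ or $1/\log\log x$. As $\e\to0$ the following hold, and the lower bounds apply already to $|\A|$.
\begin{enumerate}
\item[(a)] $W\big((\frac18-o(1))\e^{-4}\big)\le S(\e,f)\le W\big((\frac14+o(1))\e^{-4}\big)$.
\item[(b)] If $\e$-closeness is replaced by weak $\e$-closeness, the optimal bound is $W\big((\frac18+o(1))\e^{-4}\big)$.
\item[(c)] If $\e$-closeness is replaced by $q(\B)\le q(\A)+\e$, the optimal bound is $W\big((\frac14+o(1))\e^{-1}\big)$.
\end{enumerate}
\end{theorem}

We do not determine the exact constant in (a). Nor do we determine $S(\e,f)$, as opposed to $S_\square(\e,f)$, for functions that decay too slowly for Theorem \ref{thm:main}(c).

\paragraph{Organization:}
Section \ref{sec:construct} constructs the graph behind all the lower bounds. Section \ref{sec:main} outlines the argument and reduces these bounds to three key lemmas. Section \ref{sec:prelim} collects auxiliary facts, and Sections \ref{sec:force} and \ref{sec:traps} prove the key lemmas. The upper bounds and Corollary \ref{cor:examples} are proved in Section \ref{sec:upper}.

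\section{A Hard Graph for Every Error Function}\label{sec:construct}

\subsection{A reformulation of the lower bounds}

The following statement separates the number of tower-type jumps from their lengths.

\begin{theorem}\label{thm:key}
Let $\tau\le10^{-3}$ be the reciprocal of an integer, let $c_\tau=2^{-80}\tau^{16}$, and let $\e$ be small in terms of $\tau$. Suppose that the integers $0=h_0<h_1<\dots<h_N$ and the reals $1>\gamma_1\ge\dots\ge\gamma_N>0$ satisfy
\begin{equation}\label{eq:budget}
1\le N\le\Big(\frac18-2\tau\Big)\e^{-4},\qquad h_1\ge\log^*(1/\e),\qquad\sum_{t=1}^N(h_t-h_{t-1})\gamma_t^2\le c_\tau .
\end{equation}
Then there is a graph $G$ in which no index $1\le t\le N$ and equipartitions $\A,\B$ satisfy
\begin{equation}\label{eq:star}
1/\e\le|\A|<T(h_t),\qquad\irr(\B)\le4\gamma_t,\qquad\B\text{ is weakly $\e$-close to }\A .
\end{equation}
\end{theorem}

In its proof, $O(\cdot)$ and $o(\cdot)$ refer to $\e\to0$ and depend only on $\tau$. For each maximal run of indices whose $\gamma_t$ lie in one interval $(2^{-j-1},2^{-j}]$, keep only the first $\gamma_t$ and the last $h_t$. This strengthens the conclusion and multiplies the sum in (\ref{eq:budget}) by at most $4$. We therefore assume that the sum is at most $4c_\tau$ and that
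\begin{equation}\label{eq:decay}
\gamma_t\le2^{2-t}\gamma_1 .
\end{equation}
Note that $\gamma_1=o(1)$, because $h_1\to\infty$. Set $\lambda=\tau^4$.

Integrals, inner products and norms refer to the uniform probability measure on the relevant domain, and $\|\cdot\|$ is the $L^2$ norm. We identify a graph with its adjacency function. For a function $K$ of two variables, $K_\Q$ is obtained by averaging $K$ over each pair of clusters of $\Q$. Thus $q(\Q)=\|G_\Q\|^2$. We write $\|K\|_{\rm op}$ for the norm of the $L^2$ operator $g\mapsto\E_yK(\cdot,y)g(y)$. The cut norm $\|K\|_\square$ is the maximum of $|\E\,K(x,y)u(x)v(y)|$ over $[0,1]$-valued $u,v$. It is attained by indicator functions.

\subsection{A preliminary construction}

Let $R=2h_N$, and put $\alpha_r=2^{34}\lambda^{-2}\gamma_t$ for $2h_{t-1}<r\le2h_t$. These weights are non-increasing, and
\begin{equation}\label{eq:alpha}
\sum_{r=1}^R\alpha_r^2\le2^{68}\lambda^{-4}\cdot8c_\tau=2^{-9}.
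\end{equation}
Define $d_0=10$, $m_r=2^{d_0+\dots+d_r}$ and $d_{r+1}=m_r/16$. By induction, $m_r\ge16T(r)$. Let $\Omega=\prod_{r=0}^R\mathbb F_2^{d_r}$, and let $\cP_r$ partition the points $x\in\Omega$ according to $(x_0,\dots,x_r)$. It has order $m_r$.

Two clusters of $\cP_{r-1}$ are \emph{twins} if they differ only in the first bit of coordinate $r-1$. Give each cluster $Y$ a sign $\chi_Y=\pm1$ so that twins have opposite signs. All the claims of this section are proved in Section \ref{sec:prelim}.

\begin{claim}\label{clm:code}
For $1\le r\le R$ there are non-zero vectors $\xi_Y\in\mathbb F_2^{d_r}$, $Y\in\cP_{r-1}$, with the following properties. Two distinct clusters have the same vector if and only if they are twins. Every $z\ne0$ satisfies $\xi_Y\cdot z=1$ for at least a quarter of the clusters $Y$.
\end{claim}

Set $F_0=0$. For $x\in\Omega$ and $y\in Y\in\cP_{r-1}$ define the $r$th \emph{layer} $\sigma_r$ and the sum $F_r$ by
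\[
\sigma_r(x,y)=\chi_Y\,(-1)^{\xi_Y\cdot x_r}\,\one\big[|F_{r-1}(x,y)|\le\tfrac18\big],\qquad F_r=F_{r-1}+\alpha_r\sigma_r .
\]
Since $|F_r|\le\frac18+\alpha_1\le\frac14$, the symmetric function $F(x,y)=\frac12+F_R(x,y)+F_R(y,x)$ takes values in $[0,1]$.

\begin{claim}\label{clm:layers}
The layers have the following properties.
\begin{enumerate}
\item[(a)] $\sigma_r(x,y)$ depends only on $x_0,\dots,x_r$ and $y_0,\dots,y_{r-1}$. For $r\ge2$ and every $x$, both $\sigma_r(x,\cdot)$ and $\sigma_r(\cdot,x)$ have mean zero on each cluster of $\cP_{r-2}$.
\item[(b)] $\|\sigma_r\|_{\rm op}\le\sqrt{2/m_{r-1}}$.
\item[(c)] If $x,x'$ first differ in coordinate $r\ge1$, then $\|\sigma_r(x,\cdot)-\sigma_r(x',\cdot)\|^2\ge1/2$.
\end{enumerate}
\end{claim}

The vertex set of $G$ is $V=V_0\cup V_1$, where $|V_0|=\lambda n$, $|V_1|=(1-\lambda)n$, and $n$ is any sufficiently large multiple of $m_R/\lambda$. Each $V_i$ consists of equally many copies of every point of $\Omega$, and so inherits the partitions $\cP_r$. There are no edges inside $V_0$. Each $x\in V_0$ is joined to each $y\in V_1$ independently with probability $F(x,y)$. We write $\mu$ and $\nu$ for the uniform probability measures on $V$ and $V_1$, and also on their squares.

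\subsection{Placing the traps}

It remains to define $G$ on $V_1$. For $t\le N$ let $\T_t$ be the partition $\cP_{2h_t}$ of $V_1$, and let $\T_{N+1}$ be the partition into singletons. Their orders $M_t$ satisfy
\begin{equation}\label{eq:M}
M_t\ge2^{T(h_t)}\ge2^{1/\e},\qquad M_{t+1}\ge2^{M_t/16}\qquad(1\le t\le N).
\end{equation}
Starting from $K_0=1/2$, we define symmetric functions $K_t=K_{t-1}+\phi_t$ on $V_1^2$. The \emph{trap} $\phi_t$ is constant on each pair of clusters of $\T_t$. Given the earlier traps, its values on different unordered pairs are chosen independently. There are three kinds of traps.

\paragraph{Strong traps.}
Let $J=\min\{N,\lceil60\log_2(1/\e)\rceil\}$. For $t\le J$ the values of $\phi_t$ are $\pm a_t$ with equal probability, where $a_t=(\e+\gamma_t)^{1/3}$. By (\ref{eq:decay}),
\begin{equation}\label{eq:J}
\sum_{t\le J}a_t\le J\e^{1/3}+O(\gamma_1^{1/3})\le\tau/2,\qquad\text{and}\qquad\gamma_t\le\e^{60}\ \text{ for }t>J .
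\end{equation}
The clusters of $\T_J$ are called \emph{blocks}. We label them by the residues modulo $M_J$.

\paragraph{Weak traps.}
Put $\eta=(1+\tau)\e$, $L=\lfloor(\frac12-\tau)/\eta\rfloor$ and $L'=\lfloor(1-\tau)L\rfloor$. Consider the following walk on $\{-L,\dots,L\}$. The states $\pm L$ are absorbing. From any other state $z$ it moves to each of $z\pm1$ with probability $\eta$, and otherwise stays at $z$. Let $p_u$ be the probability that the walk started at $0$ does not reach $\pm L'$ in its first $u$ steps.

We form a schedule with one \emph{stage} for each $u\ge0$ such that $p_u\ge\tau$, in increasing order of $u$. Stage $u$ has $n_u=\lfloor p_u/\eta\rfloor$ \emph{rounds}. For this stage, split the residues modulo $M_J$ into $n_u$ classes whose sizes differ by at most one. A pair of blocks is \emph{active} in the $j$th round of the stage if the sum of its labels lies in the $j$th class. The vertex pairs between these blocks are then also called active. Thus each pair of blocks is active once per stage. Number all the rounds consecutively as $J+1,J+2,\dots$

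\begin{claim}\label{clm:schedule}
There are at least $N$ rounds. In a round of stage $u$, every vertex of $V_1$ forms active pairs with the same fraction $\rho$ of $V_1$, where $\rho\le2\e/\tau$ and $\rho p_u\ge\eta-1/M_J$.
\end{claim}

Let $Z_J=0$. For $J<t\le N$, obtain $Z_t$ from $Z_{t-1}$ by making one step of the walk on every pair of clusters of $\T_t$ that is active in round $t$, and leaving the other values unchanged. Set $\phi_t=\eta(Z_t-Z_{t-1})$. Then $K_t=K_J+\eta Z_t$, and $\tau/2\le K_N\le1-\tau/2$.

\paragraph{The last trap.}
Join distinct $x,y\in V_1$ with probability $K_N(x,y)$. Let $K_{N+1}$ be the resulting graph, and let $\phi_{N+1}=K_{N+1}-K_N$. Treating this rounding as a trap lets us handle partitions $\B$ of arbitrarily large order.

\medskip
For each pair of blocks, these rules define a Markov chain $K_J,K_{J+1},\dots,K_{N+1}$. Its last transition sends $w$ to $1$ with probability $w$ and to $0$ otherwise. We fix $G$ as in the next claim.

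\begin{claim}\label{clm:random}
With positive probability all of the following hold.
\begin{enumerate}
\item[(a)] On $V_0\times V_1$ we have $\|G-F\|_\square\le\gamma_N/(Rm_R)$.
\item[(b)] For every $s$ we have $\|\phi_s\|_\square\le M_s^{-1/3}$. Also $|\langle\phi_s(x,\cdot),\phi_s(x',\cdot)\rangle|\le M_s^{-1/3}$ whenever $x,x'$ lie in different clusters of $\T_s$.
\item[(c)] Let $X,Y$ be blocks, $J<t\le s\le N+1$ and $I\subseteq\mathbb R$. Let $\pi(w)$ be the probability that the chain of $(X,Y)$, started from $w$ at time $t-1$, is outside $I$ at time $s$. Then for all $X'\subseteq X$ and $Y'\subseteq Y$,
\[
\Big|\int_{X'\times Y'}\big(\one[K_s\notin I]-\pi(K_{t-1})\big)\,d\nu\Big|\le M_t^{-1/4}.
\]
\end{enumerate}
\end{claim}

\section{Proof Overview, Key Lemmas and Proof of the Lower Bounds}\label{sec:main}

The proof of the strong regularity lemma increases $q$ in two ways. A refinement that repairs irregularity $\gamma$ gains about $\gamma^2$ and adds one level to the tower. A failure of closeness gains about $\e^4$ and restarts the process with a smaller $\gamma$. Condition (\ref{eq:budget}) says that both kinds of gain fit into the available range of $q$. Theorem \ref{thm:key} says that every such sequence of steps is forced by some graph.

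The edges between $V_0$ and $V_1$ force a partition $\B$ with $\irr(\B)\le4\gamma_t$ to almost refine $\T_t$. The nested partitions and their balanced splittings go back to Gowers \cite{Gowers}. From Fox and Lov\'asz \cite{FL} we take the stopped random walk of weights, the summation of losses over all levels, and the spectral estimate for later layers. Layers that can be detected through degrees alone were used by Garbe and Hladk\'y \cite{GH}. Combining these ideas gives a short proof that allows the weights to vary.

Traps were introduced in \cite{KS}. The trap $\phi_t$ is visible to $\B$, whereas $\A$ has too few clusters to see it, so the two partitions cannot be close. We place the traps and the layers on disjoint sets of pairs, so they do not interfere. The main difficulty is that a weak trap changes only $O(\e^2)$ of the weights, each by about $\e$, and the later traps together are much larger. We show that on most pairs, $G_\B$ is close to the chain stopped at a time $\min\{\delta(x),\delta(y)\}$, where $\delta$ is a function of a single vertex. Such a stopping rule is constant on large rectangles, and therefore cannot undo the effect of $\phi_t$.

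To state the key lemmas we need a measure of approximate refinement. Let $\Q,\cP$ be partitions of the same set. Choose $x$ uniformly, and choose $x'$ uniformly in the $\Q$-cluster of $x$. Let $\sep(\Q,\cP)$ be the probability that $x,x'$ lie in different clusters of $\cP$. For partitions of $V_1$,
\begin{equation}\label{eq:sep}
1-\sep(\Q,\T_s)=\sum_{U\in\Q}\sum_{X\in\T_s}\frac{\nu(U\cap X)^2}{\nu(U)}\le\sum_{U\in\Q}\max_{X\in\T_s}\nu(U\cap X)\le\frac{|\Q|}{M_s}.
\end{equation}
If $P$ averages over the clusters of $\Q$, then every function $g$ satisfies
\begin{equation}\label{eq:var}
\|g-Pg\|^2=\tfrac12\,\E\,(g(x)-g(x'))^2 .
\end{equation}

Let $\B'$ be obtained by intersecting the clusters of $\B$ with the $2^{10}$ clusters of $\cP_0$ in each of $V_0$ and $V_1$. Let $\B_i$ be the restriction of $\B'$ to $V_i$, and let $\A_1$ be the restriction of $\A$ to $V_1$.

\begin{lemma}\label{lem:force}
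If $\irr(\B)\le4\gamma_t$, then $\sep(\B_1,\T_t)\le\lambda$.
\end{lemma}

\begin{lemma}\label{lem:strong}
If (\ref{eq:star}) holds and $j=\min\{t,J\}$, then $\sep(\A_1,\T_j)\le5\lambda$.
\end{lemma}

\begin{lemma}\label{lem:weak}
If (\ref{eq:star}) holds and $t>J$, then the pairs of clusters of $\A$ that are not concentrated cover at least a $(1+\tau/2)\e$ fraction of $V^2$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Suppose that (\ref{eq:star}) holds, and let $k=|\A|$. Lemma \ref{lem:strong} and (\ref{eq:sep}) give $k\ge M_{\min\{t,J\}}/2$. If $t\le J$, this contradicts $k<T(h_t)$ by (\ref{eq:M}). If $t>J$, it gives $1/k=o(\e)$. By weak closeness, the pairs that are not concentrated cover at most an $\e+1/k$ fraction of $V^2$, contradicting Lemma \ref{lem:weak}.
\end{proof}

We apply Theorem \ref{thm:key} with $\gamma_t=\bar f(h_{t-1})$. It then says that
\begin{equation}\label{eq:conseq}
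|\A|\ge1/\e,\quad\irr(\B)\le4f(|\A|),\quad\B\text{ weakly $\e$-close to }\A\quad\Longrightarrow\quad|\A|\ge T(h_N).
\end{equation}
Indeed, otherwise the least $t$ with $|\A|<T(h_t)$ has $f(|\A|)\le\gamma_t$, and so (\ref{eq:star}) holds. By (\ref{eq:compare}), this covers both regular and uniform partitions.

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Let $\tau=10^{-3}$, $c=c_\tau$ and $p=\lfloor c\e^{-4}\rfloor$. If $H(p)<\log^*(1/\e)$, then $T(H(p))<1/\e$ and there is nothing to prove. Otherwise let $h_1<\dots<h_N$ be the distinct values of $\lfloor H(i)\rfloor$, $i\le p$, that are at least $\log^*(1/\e)$. Then $N\le p$.

Let $w(x)=\gamma_t^2$ on $[h_{t-1},h_t)$ and $w(x)=0$ for $x\ge h_N$. For $i<p$ and $x\ge H(i)$ we have $w(x)\le\bar f(H(i))^2$, because either $\lfloor H(i)\rfloor$ is one of the $h_t$ or $\bar f(H(i))=\bar f(0)$. So the integral of $w$ over $[H(i),H(i+1)]$ is at most $\e^4$. The sum in (\ref{eq:budget}) equals $\int w\le p\e^4\le c$, and (\ref{eq:conseq}) completes the proof.
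\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{thm:const}]
Choose an integer $j\ge0$ such that $1/f(x)\ge T(\log^*x-j)$ for all large $x$. Fix $\tau$, and let
\[
N=\lfloor(\tfrac18-2\tau)\e^{-4}\rfloor,\qquad h_1=\log^*(1/\e),\qquad h_{t+1}=T(h_t-j).
\]
For small $\e$ we have $h_{t+1}\ge2h_t$ and $\gamma_t\le1/h_t$. Hence the sum in (\ref{eq:budget}) is at most $\sum_t1/h_t=o(1)$. The numbers $u_t=h_t-j-1$ satisfy $u_1\ge2$ and $u_{t+1}\ge T(u_t)$, so $h_N\ge W(N)$. As $\tau$ is arbitrarily small, (\ref{eq:conseq}) gives the lower bounds in (a) and (b).

For (c), take the small $\e'$ with $2(1-\e')\e'^4=\e$. Then $|\A|\ge1/\e\ge1/\e'$. By Lemma \ref{lem:energy} below, $q(\B)\le q(\A)+\e$ implies weak $\e'$-closeness. Now apply (b) with $\e'$.
\end{proof}

\section{Some Preliminary Lemmas}\label{sec:prelim}

We first prove the claims of Section \ref{sec:construct}.

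\begin{proof}[Proof of Claim \ref{clm:code}]
There are $p=m_{r-1}/2\ge512$ pairs of twins, and $d_r=p/8$. Give each pair an independent uniform vector. A zero or repeated vector occurs with probability at most $p^22^{-p/8}$. By Hoeffding's inequality, a given $z\ne0$ violates the last requirement with probability at most $e^{-p/8}$. Finally, $p^22^{-p/8}+(2/e)^{p/8}<1$.
\end{proof}

\begin{proof}[Proof of Claim \ref{clm:layers}]
The first assertion of (a) follows by induction. In particular, the indicator in the definition of $\sigma_r$ depends on neither $x_r$ nor $y_{r-1}$. So $\sigma_r(x,\cdot)$ takes opposite values on twins. Also $\sigma_r(x,y)$ averages to zero over $x_r$, because $\xi_Y\ne0$. This proves (a).

For (b), let $m=m_{r-1}$, and let $g(Y)$ be the mean of a function $g$ on $Y\in\cP_{r-1}$. Fix $x_0,\dots,x_{r-1}$. Then $\E_y\sigma_r(x,y)g(y)=m^{-1}\sum_Yb_Yg(Y)(-1)^{\xi_Y\cdot x_r}$, where $b_Y\in\{0,\pm1\}$ does not depend on $x_r$. Each character occurs at most twice. By Parseval's identity, the mean square over $x_r$ is at most $2m^{-2}\sum_Yg(Y)^2\le2\|g\|^2/m$.

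For (c), the functions $\sigma_j(x,\cdot)$ are pairwise orthogonal by (a). So $\|F_{r-1}(x,\cdot)\|^2\le2^{-9}$ by (\ref{eq:alpha}), and the indicator vanishes for at most $1/8$ of the points $y$. The indicator is the same for $x$ and $x'$, while $\xi_Y\cdot x_r\ne\xi_Y\cdot x'_r$ for at least $1/4$ of the clusters. Hence the difference is $\pm2$ on at least $1/8$ of the points.
\end{proof}

\begin{proof}[Proof of Claim \ref{clm:schedule}]
A step of the walk has variance $2\eta$. So the expected time to reach $\pm L'$ from a state $|z|<L'$ is $(L'^2-z^2)/2\eta$. Thus $\sum_{u\ge0}p_u=L'^2/2\eta$. By the Markov property, the terms with $p_u<\tau$ contribute at most $\tau L'^2/2\eta$. For the other terms, $n_u\ge(1-\tau)p_u/\eta$. The number of rounds is therefore at least
\[
\frac{(1-\tau)^2L'^2}{2\eta^2}=(1+o(1))\frac{(1-\tau)^4(1-2\tau)^2}{8(1+\tau)^4\e^4}\ge\Big(\frac18-2\tau\Big)\e^{-4}.
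\]
The fraction $\rho$ is the density of a class of residues, so $|\rho-1/n_u|\le1/M_J$. Both bounds on $\rho$ follow.
\end{proof}

\begin{proof}[Proof of Claim \ref{clm:random}]
By Hoeffding's inequality and a union bound over at most $2^n$ rectangles, (a) holds with probability tending to $1$ as $n\to\infty$.

Condition on $\phi_1,\dots,\phi_{s-1}$, and let $M=M_s$. The inner product in (b) is an average of $M$ terms bounded by $1$, all but two of which are independent with mean zero. So the second assertion of (b) fails with probability at most $M^2e^{-\Omega(M^{1/3})}$.

Next, let $\psi$ be a random symmetric function that is bounded by $1$ and constant on pairs of clusters of $\T_s$. Suppose its values on unordered pairs of distinct clusters are independent with mean zero. Its cut norm is attained on unions of clusters, and the diagonal contributes at most $1/M$. Hence $\|\psi\|_\square>M^{-1/3}$ has probability at most $4^Me^{-\Omega(M^{4/3})}$.

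We apply this to $\phi_s$. If $s>J$, we also apply it for each pair of blocks $X,Y$ and each state $w$ of their chain at time $s$. Here $\psi$ is $\one[K_s=w]$ minus the transition probability from $K_{s-1}$ to $w$, restricted to $(X\times Y)\cup(Y\times X)$. There are at most $M_J^2(2L+1)\le M$ such functions. By (\ref{eq:M}), the failure probabilities sum to $o(1)$ over all $s$.

To deduce (c), let $v_s(w)$ be the measure of the part of $X'\times Y'$ where $K_s=w$. Let $\Pi_s$ be the transition matrix of the chain. We have shown that $\|v_s-v_{s-1}\Pi_s\|_{\ell^1}\le(2L+1)M_s^{-1/3}$. Stochastic matrices do not increase the $\ell^1$ norm, so
\[
\|v_s-v_{t-1}\Pi_t\cdots\Pi_s\|_{\ell^1}\le(2L+1)\sum_{j\ge t}M_j^{-1/3}\le M_t^{-1/4}.\qedhere
\]
\end{proof}

The next lemma lets us cut the clusters of a regular partition into a few pieces.

\begin{lemma}\label{lem:cut}
Suppose $\Q'$ is obtained from a partition $\Q$ of $V$ by cutting each cluster into at most $D$ pieces. Then $\|G_{\Q'}-G_\Q\|_1\le D^2\irr(\Q)$ and $\irr(\Q')\le2D^2\irr(\Q)$.
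\end{lemma}

\begin{proof}
Let $b$ be the contribution of a pair $(U,U')$ to $\irr(\Q)$, and let $X\subseteq U$ and $Y\subseteq U'$ be pieces. Then $\int_{X\times Y}|G_{\Q'}-G_\Q|=|\int_{X\times Y}(G-G_\Q)|\le b$. By the triangle inequality, $|\int(G-G_{\Q'})|\le2b$ over every subrectangle of $X\times Y$. Now sum over all pairs of pieces.
\end{proof}

In particular, if $\irr(\B)\le4\gamma_t$, then
\begin{equation}\label{eq:Bprime}
\|G_{\B'}-G_\B\|_1\le2^{24}\gamma_t,\qquad\irr(\B')\le2^{25}\gamma_t .
\end{equation}

The next two lemmas concern functions on $V_1^2$. The first says that different traps cannot cancel each other after averaging. The second says that a cluster which is spread over $\T_s$ does not see $\phi_s$.

\begin{lemma}\label{lem:orth}
If $\Q'$ refines a partition $\Q$ of $V_1$, then for every $s$,
\[
\|(\phi_s)_{\Q'}-(\phi_s)_\Q\|^2\le\|G_{\Q'}-G_\Q\|^2+\e^{20}.
\]
\end{lemma}

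\begin{proof}
The map $\Pi K=K_{\Q'}-K_\Q$ is an orthogonal projection, and $\Pi G=\sum_i\Pi\phi_i$. If $P$ averages over $\Q$, then
\[
(\phi_i)_\Q(x,y)=\sum_{X,Y\in\T_i}\phi_i(X,Y)\,P\one_X(x)\,P\one_Y(y),
\]
and similarly for $\Q'$. So for $i<j$ we have $|\langle\Pi\phi_i,\Pi\phi_j\rangle|=|\langle\Pi\phi_i,\phi_j\rangle|\le2M_i^2\|\phi_j\|_\square$. By Claim \ref{clm:random}(b) and (\ref{eq:M}), the cross terms in $\|\sum_i\Pi\phi_i\|^2$ total at most $4\sum_{i<j}M_i^2M_j^{-1/3}\le\e^{20}$ in absolute value.
\end{proof}

\begin{lemma}\label{lem:rows}
If $U$ is a cluster of a partition $\Q$ of $V_1$, then for every $s$,
\[
\int_{U\times V_1}(\phi_s)_\Q^2\,d\nu\le\|\phi_s\|_\infty^2\sum_{X\in\T_s}\frac{\nu(U\cap X)^2}{\nu(U)}+\e^{20}\nu(U).
\]
\end{lemma}

\begin{proof}
By convexity, the left side is at most $\nu(U)\,\E_{x,x'\in U}\langle\phi_s(x,\cdot),\phi_s(x',\cdot)\rangle$. Bound the inner product by $\|\phi_s\|_\infty^2$ if $x,x'$ share a cluster of $\T_s$, and by Claim \ref{clm:random}(b) otherwise.
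\end{proof}

The last lemma holds in every graph, and accounts for the constants $1/4$ and $1/8$.

\begin{lemma}\label{lem:energy}
Let $\A,\B$ be equipartitions such that $\B$ refines $\A$ and $|\A|\ge1/\e$. If $\B$ is not $\e$-close to $\A$, then $q(\B)-q(\A)>(1-\e)\e^4$. If it is not weakly $\e$-close, then $q(\B)-q(\A)>2(1-\e)\e^4$.
\end{lemma}

\begin{proof}
The difference $q(\B)-q(\A)$ is the average over $(A,A')$ of $\E\Delta^2$, where $\Delta=d(U,U')-d(A,A')$ for random clusters $U\subseteq A$ and $U'\subseteq A'$ of $\B$. In either case, more than a $(1-\e)\e$ fraction of the ordered pairs fail the relevant condition. A pair that is not good has $\E\Delta^2>\e^3$.

A pair that is not concentrated has $\mathbb P(|\Delta-v|\ge\e)>\e$ for every real $v$. For every real $x$,
\[
\int_{-\e}^{\e}2(\e-|v|)\,\one[|x-v|\ge\e]\,dv\le\int_{-\e}^{|x|-\e}2(\e+v)\,dv=x^2 .
\]
Substituting $x=\Delta$ and taking expectations gives $\E\Delta^2>\e\cdot2\e^2$.
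\end{proof}

\section{Proof of Lemma \ref{lem:force}}\label{sec:force}

Let $\ell_r^i=\sep(\B_i,\cP_r)$ and $\ell_r=\ell_r^0+\ell_r^1$. These are non-decreasing in $r$, and $\ell_0=0$. We prove by induction that $\ell_b\le\lambda$ for all $b\le2h_t$. So assume that $\ell_{b-1}\le\lambda$, and put
\[
\Sigma=\sum_{r=1}^b\alpha_r(\ell_r-\ell_{r-1}).
\]
Since the weights are non-increasing, $\alpha_r\ell_r\le\Sigma$ for every $r\le b$. It therefore suffices to show that $\Sigma\le\lambda\alpha_b$.

Fix $i\in\{0,1\}$. Choose $x\in V_i$ uniformly, and choose $x'$ uniformly in its $\B_i$-cluster. Let $P$ average functions on $V_{1-i}$ over $\B_{1-i}$, and set
\[
D_i=\E\,\big\|P\big(G(x,\cdot)-G(x',\cdot)\big)\big\|_1 .
\]
For $U\in\B_i$ and $U'\in\B_{1-i}$, the sum $\sum_{x\in U}|e(x,U')-d(U,U')|U'||$ is twice the discrepancy of $(U^+,U')$, where $U^+$ consists of the vertices of above-average degree into $U'$. The triangle inequality and (\ref{eq:Bprime}) now give
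\begin{equation}\label{eq:D}
D_i\le\frac{4\irr(\B')}{\lambda(1-\lambda)}\le2^{28}\gamma_t/\lambda .
\end{equation}

We next bound $D_i$ from below. For $1\le r\le b$, let $\mathcal E_r$ be the event that $x,x'$ first differ in coordinate $r$. These events are disjoint, and $\mathbb P(\mathcal E_r)=\ell_r^i-\ell_{r-1}^i$. On $\mathcal E_r$, let $\psi=\sigma_r(x,\cdot)-\sigma_r(x',\cdot)$. This function is bounded by $2$ and constant on the clusters of $\cP_{r-1}$. By Claim \ref{clm:layers}(a),
\[
F(x,\cdot)-F(x',\cdot)=\alpha_r\psi+E_r(x,\cdot)-E_r(x',\cdot),\quad\text{where }E_r(x,y)=\sum_{j>r}\alpha_j\big(\sigma_j(x,y)+\sigma_j(y,x)\big).
\]
Write $\Delta=G-F$. Taking the inner product with $\psi$, we get on $\mathcal E_r$ that
\begin{equation}\label{eq:three}
2\big\|P(G(x,\cdot)-G(x',\cdot))\big\|_1\ge\alpha_r\|P\psi\|^2+\langle E_r(x,\cdot)-E_r(x',\cdot),P\psi\rangle+\langle\Delta(x,\cdot)-\Delta(x',\cdot),P\psi\rangle .
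\end{equation}

\emph{The first term.} By (\ref{eq:var}), $\|\psi-P\psi\|^2\le8\ell_{r-1}\le1/4$. So Claim \ref{clm:layers}(c) gives $\|P\psi\|^2\ge1/4$.

\emph{The second term.} By Claim \ref{clm:layers}(a), every row of $E_r$ is orthogonal to $\psi$. We may therefore replace $P\psi$ by $P\psi-\psi$. For $Y\in\cP_{r-1}$ let $g_Y=P\one_Y-\one_Y$, and put $u(x)=\sum_Y|\langle E_r(x,\cdot),g_Y\rangle|$. The second term is at most $2u(x)+2u(x')$ in absolute value.

By (\ref{eq:var}), $\sum_Y\|g_Y\|^2=\ell_{r-1}^{1-i}\le\ell_r$. By Claim \ref{clm:layers}(b), $\|E_r\|_{\rm op}\le4\alpha_r/\sqrt{m_r}$. Hence $\|u\|\le4\alpha_r\sqrt{\ell_rm_{r-1}/m_r}$. Both $x$ and $x'$ are uniformly distributed, so the Cauchy--Schwarz inequality gives
\[
\E\big[\one_{\mathcal E_r}(2u(x)+2u(x'))\big]\le4\sqrt{\ell_r}\,\|u\|\le16\cdot2^{-m_{r-1}/32}\alpha_r\ell_r\le16\cdot2^{-m_{r-1}/32}\,\Sigma .
\]
Since $m_0=2^{10}$, the sum of these bounds over $r$ and $i$ is at most $\Sigma/8$.

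\emph{The third term.} We have $|\langle\Delta(x,\cdot),P\psi\rangle|\le2\sum_Y|\langle\Delta(x,\cdot),P\one_Y\rangle|$. The right side has expectation at most $4m_R\|\Delta\|_\square$, and the same holds for $x'$. By Claim \ref{clm:random}(a), the total over $r$ and $i$ is at most $16\gamma_t$.

Now integrate (\ref{eq:three}) over $\mathcal E_r$, and sum over $r\le b$ and $i\in\{0,1\}$. This gives
\[
2(D_0+D_1)\ge\Sigma/4-\Sigma/8-16\gamma_t .
\]
By (\ref{eq:D}), $\Sigma\le2^{34}\gamma_t/\lambda\le\lambda\alpha_b$, as required.\qed

\section{Proof of Lemmas \ref{lem:strong} and \ref{lem:weak}}\label{sec:traps}

Throughout this section we assume (\ref{eq:star}). For a concentrated pair $(A,A')$, let $c(A,A')\in[0,1]$ be a number witnessing this. Put $c(A,A')=0$ for the other pairs, and regard $c$ as a function on $V^2$.

\subsection{Proof of Lemma \ref{lem:strong}}

The pairs that are not concentrated have measure at most $2\e$, so $\|G_\B-c\|_1\le4\e$. Among functions constant on the pairs of $\A_1$, the best $L^2$ approximation to $G_{\B_1}$ is $G_{\A_1}$. Using (\ref{eq:Bprime}) and $\gamma_t\le\gamma_j$, we obtain on $V_1^2$ that
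\[
\|G_{\B_1}-G_{\A_1}\|^2\le\|G_{\B_1}-c\|_1=O(\e+\gamma_t)=O(a_j^3).
\]
Lemma \ref{lem:orth} then gives $\|(\phi_j)_{\B_1}-(\phi_j)_{\A_1}\|^2=o(a_j^2)$.

By Lemma \ref{lem:force}, $\sep(\B_1,\T_j)\le\lambda$. So (\ref{eq:var}), applied on $V_1^2$, gives $\|\phi_j-(\phi_j)_{\B_1}\|^2\le4\lambda a_j^2$. By Pythagoras' theorem,
\[
\|(\phi_j)_{\A_1}\|^2\ge(1-4\lambda-o(1))\,a_j^2 .
\]
On the other hand, Lemma \ref{lem:rows} and (\ref{eq:sep}) bound the left side by $(1-\sep(\A_1,\T_j))a_j^2+\e^{20}$. The lemma follows.\qed

\subsection{The densities of $\B$}

From now on $t>J$, so $\gamma_t\le\e^{60}$. Let $\kappa=\e^{20}$. For $U\in\B_1$ and $X\in\T_s$, call $U\cap X$ \emph{heavy} if $|U\cap X|\ge\kappa|U|$. Let $\Lambda_s$ be the union of the heavy sets at level $s$. Then $\Lambda_1\supseteq\dots\supseteq\Lambda_{N+1}$. Let $\delta(x)$ be the number of these sets that contain $x$, and define
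\[
\widetilde K(x,y)=K_{\min\{\delta(x),\delta(y)\}}(x,y)=\frac12+\sum_{s=1}^{N+1}\phi_s(x,y)\,\one_{\Lambda_s\times\Lambda_s}(x,y).
\]

\begin{claim}\label{clm:structure}
We have $\nu(V_1\setminus\Lambda_t)\le2\lambda$, and $\|G_\B-\widetilde K\|_1=O(\e^6)$ on $V_1^2$.
\end{claim}

\begin{proof}
A vertex outside $\Lambda_t$ is separated by $\T_t$ from at least a $1-\kappa$ fraction of its $\B_1$-cluster. So the first assertion follows from Lemma \ref{lem:force}.

Fix $s$. Let $\Q$ cut each $U\in\B_1$ into its heavy sets at level $s$ and the remainder $U^\circ=U\setminus\Lambda_s$. There are at most $1+1/\kappa$ pieces. Lemma \ref{lem:cut} and (\ref{eq:Bprime}) give
\[
\|G_\Q-G_{\B_1}\|^2\le\|G_\Q-G_{\B_1}\|_1=O(\gamma_t/\kappa^2)=O(\e^{20}).
\]
By Lemma \ref{lem:orth}, $\|(\phi_s)_\Q-(\phi_s)_{\B_1}\|^2=O(\e^{20})$.

On $\Lambda_s\times\Lambda_s$ we have $(\phi_s)_\Q=\phi_s$. Each cluster of $\T_s$ meets $U^\circ$ in measure at most $\kappa\nu(U)$. So by Lemma \ref{lem:rows}, the integral of $(\phi_s)_\Q^2$ over $U^\circ\times V_1$ is at most $2\e^{20}\nu(U)$. Summing over $U$ and using symmetry gives $\|(\phi_s)_\Q-\phi_s\one_{\Lambda_s\times\Lambda_s}\|^2\le4\e^{20}$. Therefore
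\[
\|(\phi_s)_{\B_1}-\phi_s\one_{\Lambda_s\times\Lambda_s}\|=O(\e^{10}).
\]
Summing over the $N+1\le\e^{-4}$ values of $s$ gives $\|G_{\B_1}-\widetilde K\|=O(\e^6)$. Finally, (\ref{eq:Bprime}) lets us replace $G_{\B_1}$ by $G_\B$ in the $L^1$ norm.
\end{proof}

We also need to know that later steps of the chain cannot undo the spread created in round $t$.

\begin{claim}\label{clm:spread}
Consider a pair of blocks that is active in round $t$, an open interval $I$ of length $2\eta$, and a time $t\le s\le N+1$. Let $\pi$ be the probability that the chain of this pair, started from $Z_{t-1}=z$, has $K_s\notin I$.
\begin{enumerate}
\item[(a)] If $I$ contains neither of the absorbing values $K_J\pm\eta L$, then $\pi\ge\eta$ for every $z$.
\item[(b)] Otherwise, $\pi\ge\tau/2$ whenever $|z|<L'$.
\end{enumerate}
\end{claim}

\begin{proof}
If $s=N+1$, then each of the values $0,1$ has probability at least $\tau/2\ge\eta$, and $I$ misses one of them. So let $s\le N$.

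In (a) we may assume that $|z|<L$. Condition the step in round $t$ to be $+1$ or $-1$; each has probability $\eta$. Couple the two resulting walks by using the same later increments. If one of them is absorbed by time $s$, its value of $K_s$ is outside $I$. If neither is absorbed, their values of $K_s$ differ by $2\eta$, so again one is outside $I$. Hence $\pi\ge\eta$.

In (b), suppose by symmetry that $K_J+\eta L\in I$. Then $K_s\in I$ implies $Z_s+L\ge2L-1$. The variable $Z_s+L$ is non-negative and has mean $z+L\le L+L'-1$. Markov's inequality gives $\pi\ge(L-L')/(2L-1)\ge\tau/2$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:weak} via Claims \ref{clm:structure} and \ref{clm:spread}}

Suppose that round $t$ belongs to stage $u$. Below, ``active'' refers to this round. Let $D\subseteq V_1^2$ be the set of active pairs with $|Z_{t-1}|<L'$. The chain of an active pair of blocks has made exactly $u$ steps of the walk before round $t$. Apply Claim \ref{clm:random}(c), from time $J$ to time $t-1$, to each such pair. This gives $\nu(D)\ge\rho p_u-M_J^2M_{J+1}^{-1/4}$, which is also trivially true when $t=J+1$. By Claim \ref{clm:schedule},
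\begin{equation}\label{eq:muD}
\mu(D)\ge(1-\lambda)^2\eta-o(\e).
\end{equation}
We show that almost all of $D$ lies in pairs of clusters that are not concentrated.

For $A\in\A$, let $X_A$ be a block with the largest intersection with $A$, and let $A^*=A\cap X_A\cap\Lambda_t$. A vertex that lies in no $A^*$ is in $V_0$, or in some $(A\cap V_1)\setminus X_A$, or in $V_1\setminus\Lambda_t$. By Lemma \ref{lem:strong}, (\ref{eq:sep}) and Claim \ref{clm:structure}, these vertices have measure at most $\lambda+5\lambda+2\lambda=8\lambda$.

Call $A$ \emph{pure} if $|A^*|\ge(1-\tau/4)|A|$. The other clusters have total measure at most $32\lambda/\tau$. So the sets $A^*$ with $A$ pure cover all but $40\lambda/\tau=40\tau^3$ of $V$. By Claim \ref{clm:schedule}, the active pairs with an uncovered endpoint have measure at most
\begin{equation}\label{eq:lost}
2\cdot40\tau^3\rho\le160\tau^2\e\le\tau\e/4 .
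\end{equation}

Every other element of $D$ lies in some $A^*\times A'^*$, where $A,A'$ are pure and $(X_A,X_{A'})$ is active. Fix such a pair $(A,A')$, and suppose that it is concentrated. Let $I$ be the open interval of length $2\eta$ centered at $c(A,A')$. Put
\[
w=\mu(A^*\times A'^*),\qquad\beta=\mu\big\{(x,y)\in A^*\times A'^*:|G_\B-\widetilde K|\ge\tau\e\big\}+(N+1)^2M_t^{-1/4}.
\]
Over all such pairs, the numbers $w$ sum to at most $\rho=O(\e)$. The numbers $\beta$ sum to $O(\e^5)$, by Claim \ref{clm:structure} and because $|\A|$ and $1/\e$ are at most $\log_2M_t$.

Split $A^*\times A'^*$ into at most $(N+1)^2$ rectangles according to $(\delta(x),\delta(y))$. On each rectangle, $\widetilde K=K_s$ for a fixed $s\ge t$. Let $\pi(x,y)$ be the probability in Claim \ref{clm:spread} for this $s$ and for $z=Z_{t-1}(x,y)$. If $\widetilde K\notin I$, then $|G_\B-c|\ge\e$ or $|G_\B-\widetilde K|\ge\tau\e$. Applying Claim \ref{clm:random}(c) to each rectangle, and then using concentration and purity, we get
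\[
\int_{A^*\times A'^*}\pi\,d\mu\le\e\,\mu(A\times A')+\beta\le(1+3\tau/4)\e w+\beta .
\]
In case (a) of Claim \ref{clm:spread} the left side is at least $(1+\tau)\e w$, so $w\le4\beta/(\tau\e)$. In case (b) it is at least $\frac\tau2\mu(D\cap(A^*\times A'^*))$. In both cases,
\[
\mu\big(D\cap(A^*\times A'^*)\big)=O(\e w+\beta/\e).
\]
The sum of these bounds over all the concentrated pairs under consideration is $O(\e^2)$. By (\ref{eq:muD}) and (\ref{eq:lost}), the pairs that are not concentrated have measure at least
\[
(1-\lambda)^2(1+\tau)\e-\tau\e/4-o(\e)\ge(1+\tau/2)\e .
\]
This proves Lemma \ref{lem:weak}.\qed

\section{Proof of the Upper Bounds}\label{sec:upper}

We use the increment arguments of \cite{Sz,afks}, charging every level of the tower to the increase of $q$ that produced it. In a graph of density $d$, all values of $q$ lie in $[d^2,d]$, an interval of length at most $1/4$.

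\begin{lemma}\label{lem:refine}
For $0<\gamma<1$, every equipartition $\A$ is refined by an equipartition $\B$ with $\irr(\B)\le\gamma$ and
\[
\log^*|\B|\le\max\{\log^*|\A|,\log^*(4/\gamma)\}+8\,\frac{q(\B)-q(\A)}{\gamma^2}.
\]
\end{lemma}

\begin{proof}
Suppose an equipartition $\Q$ of order $m$ has $\irr(\Q)>\gamma$. Then $\langle G-G_\Q,\psi\rangle>\gamma$, where $\psi$ is a signed sum of indicators of rectangles, one in each pair of clusters. The sides of these rectangles cut each cluster into at most $4^m$ atoms. List the vertices of each cluster atom by atom, and cut the list into $4^m\lceil4/\gamma\rceil$ equal pieces. Call the resulting partition $\Q'$.

The pieces that meet two atoms cover at most a $\gamma/4$ fraction of $V$. Change $\psi$ to $0$ on all pairs with an endpoint in such a piece. The new function $\psi'$ is constant on the pairs of $\Q'$, so
\[
\|G_{\Q'}-G_\Q\|\ge\langle G-G_\Q,\psi'\rangle\ge\gamma/2 .
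\]
Thus $q(\Q')\ge q(\Q)+\gamma^2/4$. If $m$ and $4/\gamma$ are at most $T(h)$, then $|\Q'|\le T(h)^24^{T(h)}\le T(h+2)$. Now iterate, starting from $\A$.
\end{proof}

Let $\Phi(x)=x+\e^4/\bar f(x)^2$. This is an increasing function, and $H(i+1)=\Phi(H(i))$.

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Start with $h_0=0$ and an equipartition $\A_0$ of order $\lceil1/\e\rceil$. Obtain $\A_{i+1}$ from $\A_i$ by Lemma \ref{lem:refine} with $\gamma=\bar f(h_i)$, and put $h_{i+1}=\log^*|\A_{i+1}|$. Note that $\bar f(h_i)\le f(|\A_i|)$. By Lemma \ref{lem:energy}, there is $N\le\e^{-4}$ such that $\A_N$ is $\e$-close to $\A_{N-1}$. This pair is $(\e,f)$-uniform, and $|\A_N|\le T(h_N)$.

For $i<N$, give each integer $h\in[h_i,h_{i+1})$ the weight $\bar f(h_i)^2$. We bound the total weight in three parts.
\begin{itemize}
\item Integers with $h<\log^*|\A_i|$ occur only for $i=0$. They weigh at most $1$ in total, by hypothesis.
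\item An integer with $h<\log^*(4/\bar f(h_i))$ weighs at most $16/T(h)^2$. These sum to at most $22$.
\item By Lemma \ref{lem:refine}, the remaining integers weigh at most $8(q(\A_N)-q(\A_0))\le2$ in total.
\end{itemize}
So $\sum_i(h_{i+1}-h_i)\bar f(h_i)^2\le25$. Starting from any point at least $h_i$, it takes at most $1+\e^{-4}(h_{i+1}-h_i)\bar f(h_i)^2$ applications of $\Phi$ to reach $h_{i+1}$. Hence $h_N\le H(26\e^{-4})$.
\end{proof}

\begin{claim}\label{clm:escape}
Under the hypothesis of Theorem \ref{thm:main}(c), there is $B=B(a)\ge1$ such that $\Phi(x)\ge x^{a+1/2}$ for all $x\ge\e^{-B}$. Moreover, $H(i)\ge\e^{-B}$ for some $i=o(\e^{-4})$.
\end{claim}

\begin{proof}
We have $\bar f(x)^{-2}\ge\max\{\lfloor x\rfloor,\log^*(1/\e)\}^{2a}$. This gives the first assertion, because $2a>a+1/2$. At most $1+\e^{-4}\bar f(0)^2$ of the values $H(i)$ lie in $[0,1)$, and at most $1+\e^{-4}2^j\bar f(2^j)^2$ of them lie in $[2^j,2^{j+1})$. Summing over $2^j\le\e^{-B}$ gives $O_a\big(\log(1/\e)+\e^{-4}(\log^*(1/\e))^{1-2a}\big)=o(\e^{-4})$.
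\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(c)]
By (\ref{eq:compare}) we have $S(\e,f)\le S_\square(\e,f^4)$, and part (b) applies to $f^4$. For $x\ge\e^{-B}$, the map associated with $f^4$ satisfies
\[
x+\e^4/\bar f(x)^8\le\e^{-12}\Phi(x)^4\le\Phi(x)^{16}.
\]
Choose $j$ with $(a+1/2)^j\ge16$. By Claim \ref{clm:escape}, the right side is at most the $(j+1)$st iterate of $\Phi$ at $x$, and $H(\e^{-4})\ge\e^{-B}$. So we may take $C_a=1+26(j+1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
We estimate $H$ and apply Theorem \ref{thm:main}. If $f=\e$, then $H(i)=i\e^2$.

If $a=1/2$, then $\bar f(x)^{-2}\le x+\log^*(1/\e)$, so $H(i)\le(1+\e^4)^i\log^*(1/\e)$. Decreasing $a$ cannot increase $S_\square$, and we always have $S_\square\ge1/\e$.

If $a>1/2$, combine Claim \ref{clm:escape} with $\Phi(x)\le\max\{x,1/\e\}^{2a+1}$. This gives $\log\log H(C\e^{-4})=\Theta(\e^{-4})$ for each fixed $C>0$.

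If $f(x)=2^{-\log^*x}$, then Claim \ref{clm:escape} applies with $a=1$, and $2^x\le\Phi(x)\le5^x$ for $x\ge1/\e$. Hence $H(C\e^{-4})=T(\Theta(\e^{-4}))$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm:const}]
Start with $\A_0$ of order $\lceil1/\e\rceil$. Obtain $\A_{i+1}$ from $\A_i$ by Lemma \ref{lem:refine} with $\gamma=f(|\A_i|)^4$. Then $\A_{i+1}$ is $f(|\A_i|)$-regular. Stop as soon as $\A_i,\A_{i+1}$ satisfy the relevant closeness condition. By Lemma \ref{lem:energy}, in cases (a), (b) and (c) the number $N$ of steps is at most
\[
1+\frac1{4(1-\e)\e^4},\qquad1+\frac1{8(1-\e)\e^4},\qquad1+\frac1{4\e},
\]
respectively.

Choose an integer $j\ge0$ with $1/f(x)\le T(\log^*x+j)$, and let $x_i=\log^*|\A_i|$. For small $\e$, Lemma \ref{lem:refine} gives $x_{i+1}\le3T(x_i+j)^8\le T(x_i+j+1)$. So $v_i=x_i+j+2$ satisfies $v_{i+1}\le T(v_i)$. Since $v_0\le W(v_0)$, we conclude that $|\A_N|\le W(N+v_0+1)$. Finally, $v_0=O(\log^*(1/\e))$.
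\end{proof}

\end{document}
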